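\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\def\L{{\bf L}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\TV{\hbox{\rm Tot.Var.}}
\def\O{{\cal O}}
\def\D{{\cal D}}
\def\M{{\cal M}}
\def\B{{\cal B}}
\def\W{{\cal W}}
\def\wt{\widetilde}
\def\step#1{\medskip\noindent{\bf #1.}}
\def\pf{\noindent{\bf Proof.} }
\def\eop{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Uniform Stability and Ergodicity for Periodic Solutions of
$2\times2$ Hyperbolic Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
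Periodic solutions of a genuinely nonlinear $2\times2$ hyperbolic system have infinite
total variation on the line, and the known bounds on their $\L^1$ distance deteriorate as
$t\to\infty$. We prove that two solutions with the same mean and with small variation $V$
per period satisfy an $\L^1$ estimate with constant $1+\O(V)$, for all times. The proof also
shows that their difference cancels inside shocks. This leads to an ergodic theorem.
If the system receives small random kicks, at intervals comparable with the breaking time,
then it has a unique stationary measure, and solutions driven by the same kicks converge
to each other at an exponential rate. No viscosity or damping is present.
The result is a counterpart for systems of the theorem of E, Khanin, Mazel and Sinai on the
Burgers equation. It applies to isentropic gas dynamics at low Mach number.
\end{abstract}

\section{Introduction}\label{sec:1}

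Let
\begin{equation}\label{1}
u_t+f(u)_x~=~0
\end{equation}
be a system of two conservation laws with smooth flux, strictly hyperbolic and genuinely
nonlinear near the origin. If the initial data have small total variation, the entropy weak
solution is unique, and the $\L^1$ distance between two solutions never exceeds a fixed
multiple of its initial value \cite{Bbook,BC95,BDL,BLY}. Glimm and Lax \cite{GL} showed that
a small $\L^\infty$ norm is enough for global existence; see also \cite{BCM}.
Their model case is that of space-periodic solutions, whose variation over one period
decays like $1/t$.

The stability of these solutions is more delicate, because their total variation on the
line is infinite. An estimate of Bressan, Marconi and Vaidya \cite{BMV} gives, after
rescaling, a Lipschitz constant $\O(1)\cdot(t_2/t_1)^\alpha$ for the flow between times
$t_1<t_2$, where $\alpha>0$ is small with the amplitude. Letting $t_1\to0$, they proved
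uniqueness for solutions whose variation decays quickly. Cheng, Faile and Krupa \cite{CFK}
then obtained uniqueness for data in $H^s$, $s>0$. The present paper concerns the other end of the
time axis, $t_2\to\infty$, where this Lipschitz constant is again unbounded.

The question becomes essential when a force keeps the solution from decaying. Any constant
larger than one is then paid over and over, and one cannot exclude that nearby solutions
separate exponentially. For scalar equations the opposite happens.
E, Khanin, Mazel and Sinai \cite{EKMS} proved that the randomly forced Burgers equation on
the circle has a unique stationary measure with given mean, and that the force determines
one solution, defined for all times, which attracts the others. We refer to \cite{IK} for
kicked forces and several space dimensions, to \cite{BK,IKZ} for exponential rates, and to
\cite{DV,DS} for other scalar equations. These works rely on a variational formula, a
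comparison principle, or the $\L^1$ contraction. None of these is available for systems; see
in particular \cite{Te}. For the stochastic isentropic Euler equations, martingale solutions
are constructed in \cite{BV}, and their long time behavior in the presence of damping is
studied in \cite{DKT}. We know of no previous uniqueness theorem for the stationary measure of a
genuinely nonlinear system without damping.

To fix the notation, let $\lambda_1<\lambda_2$ be the eigenvalues of $Df$. After an affine
change of the unknown we can assume
\begin{equation}\label{norm}
f(0)=0,\qquad Df(0)={\rm diag}(\bar\lambda_1,\bar\lambda_2),\qquad
\frac{\partial\lambda_i}{\partial u_i}(0)=1,\qquad i=1,2.
\end{equation}
We use the norm $|u|=|u_1|+|u_2|$ on $\R^2$. All functions have period one in space.
We write $\|\cdot\|$ for the $\L^1$ norm and $\TV$ for the variation on $\T=\R/\Z$, and set
\[
\D(V)~\doteq~\Big\{u:\T\mapsto\R^2\,;~~\int_\T u\,dx=0,\quad\TV\{u\}\le V\Big\}.
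\]
By finite propagation speed, the semigroup of \cite{BC95} acts on periodic data as long as
their variation per period stays small. We denote it by $S_t$. On $\D(V)$, with $V$ small, it is
defined for all $t\ge0$ (see Corollary~\ref{c:decay}).

Next, consider the randomly kicked system
\begin{equation}\label{kick}
u_t+f(u)_x~=~\ve\sum_k\eta_k(x)\,\delta_{k/\ve}(t).
\end{equation}
Here $1/\ve$ is the order of the time in which a wave of size $\ve$ breaks.
The states $u^k=u(k/\ve+,\cdot)$ form the Markov chain
\begin{equation}\label{chain}
u^k~=~S_{1/\ve}\,u^{k-1}+\ve\,\eta_k\,.
\end{equation}
Our assumption on the kicks is
\begin{itemize}
\item[{\bf (H)}] {\it The $\eta_k$, $k\in\Z$, are independent, identically distributed random
elements of $\L^1(\T;\R^2)$, with values in $\D(B)$ for some $B>0$. There are a vector
$\beta\in\R^2$ with $\beta_1\beta_2\ne0$ and three distinct points
$\theta^1,\theta^2,\theta^3\in\T$ such that, setting
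$\phi_\theta(x)\doteq\beta\sin2\pi(x-\theta)$, for every $\zeta>0$ each of the events
\[
\TV\{\eta_k\}<\zeta,\qquad\qquad\TV\{\eta_k-\phi_{\theta^l}\}<\zeta,\quad l=1,2,3,
\]
has positive probability.}
\end{itemize}
The main example is isentropic gas dynamics with Mach number $\ve$,
\begin{equation}\label{euler}
\rho_t+m_x=0,\qquad
m_t+\Big(\frac{m^2}\rho+\frac{\rho^\Gamma}{\ve^2}\Big)_x=\sum_kg_k(x)\,\delta_k(t),
\qquad\Gamma\ge1,
\end{equation}
near $(\rho,m)=(1,0)$. It takes the form \eqref{kick} in the variables $t/\ve$ and $\ve m$.
Condition (H) holds, for instance, if the $g_k$ are independent and uniformly distributed on a ball
centered at the origin in the span of $\cos2\pi jx$, $\sin2\pi jx$, $1\le j\le J$.
Any radius and any $J\ge1$ are allowed.

Our argument has two ingredients.
\begin{itemize}
\item[{\bf (1)}] {\it Transport of the difference.} In \cite{BMV} the system is compared with
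a tangent Temple system. Here we change the space variable so that it becomes tangent, in its
characteristic speeds, to two decoupled Burgers equations. Each component of the difference
of two solutions then solves a linear transport equation, up to an error. With a periodic
version of the weights of Liu and Yang \cite{BLY,LY}, we show that over one breaking time the
mass of the error is $\O(V)$ times the initial distance.
\item[{\bf (2)}] {\it Cancellation in a shock.} The difference has zero mean, so its positive
and negative parts cancel when they enter the same shock. A long run of weak kicks, followed by
a nearly sinusoidal one, produces in each family one shock that absorbs everything except a
short arc. This scenario comes from the theory of the Burgers equation \cite{BK,EKMS}.
We show that it reduces the distance by a fixed factor, however close the two solutions are.
This outweighs the errors in (1).
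\end{itemize}

We obtain the following results.

\begin{theorem}\label{t:1}{\bf (Uniform stability of periodic solutions).}
Under the above assumptions on $f$, there exist $V_0,C>0$ such that, for $V\le V_0$ and
$\bar u,\bar v\in\D(V)$,
\begin{equation}\label{lip}
\|S_t\bar u-S_t\bar v\|~\le~(1+CV)\,\|\bar u-\bar v\|\qquad\hbox{for all }t\ge0.
\end{equation}
\end{theorem}

Call $\W$ the Wasserstein distance between laws on $\L^1$, that is, the infimum of
$\E\|u-v\|$ over all couplings.

\begin{theorem}\label{t:2}{\bf (Ergodicity).}
Assume (H). There exist $\ve_0,C,\gamma>0$, depending only on $f$ and on the law of the
kicks, such that for $0<\ve\le\ve_0$ the chain \eqref{chain} is well defined on $\D(V_0)$
and has the following properties.
\begin{itemize}
\item[(i)] Two solutions with data $u^0,v^0\in\D(V_0)$, driven by the same kicks, satisfy
\begin{equation}\label{sync}
\E\|u^k-v^k\|~\le~Ce^{-\gamma k}\,\|u^0-v^0\|\qquad\hbox{for all }k\ge0.
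\end{equation}
\item[(ii)] Up to null sets, there is exactly one solution $(u_*^k)_{k\in\Z}$ in $\D(V_0)$
such that each $u_*^k$ is a function of $(\eta_l)_{l\le k}$. It is stationary, and for every
$u^0\in\D(V_0)$ one has $e^{\gamma k/2}\|u^k-u_*^k\|\to0$ almost surely.
\item[(iii)] The law $\pi_\ve$ of $u_*^0$ is the only stationary probability measure on $\D(V_0)$.
For every initial law on $\D(V_0)$, one has $\W({\rm law}(u^k),\pi_\ve)\le Ce^{-\gamma k}$.
\end{itemize}
\end{theorem}

The limit $\ve\to0$ can be identified. Let $\B_\tau$ be the semigroup of entropy solutions of
$b_\tau+(b^2/2)_X=0$ on $\T$.

\begin{cor}\label{c:3}{\bf (Burgers statistics).}
Assume in addition that the law of $\eta_k$ is invariant under translations of $\T$.
As $\ve\to0$, the law of the $i$-th component of $u_*^0/\ve$ converges in $\W$ to a stationary
measure of the kicked Burgers equation $b^k=\B_1b^{k-1}+\eta_{k,i}$, namely to the limit as
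$k\to\infty$ of the law of $b^k$ with $b^0=0$.
\end{cor}

Theorem~\ref{t:2} also gives the long time behavior for data of infinite variation.
A periodic Glimm--Lax solution with zero mean and small $\L^\infty$ data has variation
$\O(\ve)$ at the time of the first kick. All such solutions are therefore attracted by the
same $u_*$. On the other hand, the whole analysis takes place near a constant state.
We do not treat white noise or other forces that produce large amplitudes.

The paper is arranged as follows. Section~\ref{sec:2} introduces the new space variable.
In Section~\ref{sec:3} we describe the front tracking approximations and derive a one-sided
estimate. Section~\ref{sec:4} contains the transport estimate, from which
Theorem~\ref{t:1} follows in Section~\ref{sec:5}. The cancellation is proved in
Section~\ref{sec:6}, and Theorem~\ref{t:2} and its corollary in Section~\ref{sec:7}.

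\section{A change of the space variable}\label{sec:2}

We use a variant of the passage from Eulerian to Lagrangian coordinates, whose validity for
weak solutions was shown by Wagner \cite{W}. Define $a\in\R^2$ by
\[
a_1=\frac{\partial_{u_1}\lambda_2(0)}{\bar\lambda_1-\bar\lambda_2}\,,\qquad\qquad
a_2=\frac{\partial_{u_2}\lambda_1(0)}{\bar\lambda_2-\bar\lambda_1}\,,
\]
and consider the system
\begin{equation}\label{new}
U_t+F(U)_y=0,\qquad\hbox{where}\quad U\doteq\frac u{1+a\cdot u}\,,\quad
F(U)\doteq f(u)-\big(a\cdot f(u)\big)U.
\end{equation}

\begin{lemma}\label{l:21}
Near the origin, \eqref{new} is strictly hyperbolic and genuinely nonlinear. It has Riemann
coordinates $w=U+\O(|U|^2)$ in which its characteristic speeds $\mu_i$ and its unknown satisfy
\begin{equation}\label{nf}
\mu_i(w)=\bar\lambda_i+w_i+\O(|w|^2),\qquad\qquad
\frac{\partial^2U}{\partial w_1\partial w_2}(0)=0.
\end{equation}
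\end{lemma}

\pf We have $(1+a\cdot u)\,dU=du-(a\cdot du)U$ and $dF=df-(a\cdot df)U-(a\cdot f)\,dU$.
If $du$ is an $i$-th eigenvector of $Df$, it follows that $dF=\mu_i\,dU$ with
\[
\mu_i~=~(1+a\cdot u)\lambda_i(u)-a\cdot f(u).
\]
Hence $\partial_{u_j}\mu_i(0)=\partial_{u_j}\lambda_i(0)+a_j(\bar\lambda_i-\bar\lambda_j)$,
which equals $1$ if $i=j$ and $0$ otherwise. Since $DF(0)$ is diagonal, we can choose Riemann
coordinates tangent to $U$ at the origin. This gives the first formula.
Equating the mixed derivatives in $F_{w_i}=\mu_iU_{w_i}$ we find
$(\mu_1-\mu_2)U_{w_1w_2}=\mu_{2,w_1}U_{w_2}-\mu_{1,w_2}U_{w_1}$, which vanishes at the origin.
\eop

A small weak solution $u$ of \eqref{1} has a Lipschitz potential $P$ with $P_x=u$,
$P_t=-f(u)$. Set
\begin{equation}\label{y}
y~=~x+a\cdot P(t,x).
\end{equation}
The map $(t,x)\mapsto(t,y)$ is bi-Lipschitz. In the new variables $P_y=U$ and $P_t=-F(U)$,
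so $U$ solves \eqref{new}. We call $U$ the {\it transform} of $u$.
A jump with speed $s$ becomes a jump with speed $s'=(1+a\cdot u^\pm)s-a\cdot f(u^\pm)$, and
$\mu_i(U^\pm)-s'=(1+a\cdot u^\pm)(\lambda_i(u^\pm)-s)$. The Lax conditions are thus preserved.
The inverse transformation has the same form, with $-a$ in place of $a$.

By \cite{BDL}, a weak solution with values in the domain of the small-variation semigroup,
whose jumps are all admissible, is a semigroup trajectory. We apply this to data cut off
outside a bounded interval, and use finite propagation speed. It follows that \eqref{y} maps the
periodic semigroup solutions of \eqref{1} to those of \eqref{new}, and conversely.
If $u$ is periodic with zero mean, then $P$ is periodic, and $U$ has period one and zero mean.
We always choose $P$ with zero mean at the initial time.

\begin{lemma}\label{l:22}
Let $u,\wt u\in\D(2V)$ have primitives $P,\wt P$ of size $\O(V)$, with $V$ small, and let
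$U,\wt U$ be their transforms. For $i=1,2$ and every Lipschitz function $\vp$ on $\T$,
\[
\int\vp\,|\wt U_i-U_i|\,dy-\int\vp\,|\wt u_i-u_i|\,dx
~=~\O(V)\,\|\vp\|_{W^{1,\infty}}\Big(\|\wt u-u\|+\|\wt P-P\|_{\L^\infty}\Big).
\]
\end{lemma}

\pf Let $y(x),\wt y(x)$ be the two changes of variable, and $\chi=\wt y^{\,-1}\circ y$.
Then $|\chi(x)-x|\le h$, where $h=\O(1)\|\wt P-P\|_{\L^\infty}$. Therefore
\[
\|\wt u\circ\chi-\wt u\|~\le~\int_0^1\TV\big\{\wt u\,;\,[x-h,x+h]\big\}\,dx~\le~4Vh.
\]
Moreover $(\wt U-U)\circ y=\wt u\circ\chi-u+\O(V)|\wt u\circ\chi-u|$.
To conclude, substitute $y=y(x)$ in the first integral, and use $y'(x)=1+\O(V)$ and
$y(x)-x=\O(V)$. \eop

\section{Front tracking approximations}\label{sec:3}

In Sections~\ref{sec:3}--\ref{sec:5} we fix $K\ge1$ and work on the time interval $[0,K/V]$.
The number $V$ is small, depending on $K$. The constants in the Landau symbols depend only on $f$
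and $K$.

Let $\bar u\in\D(V)$, and let $\bar w$ denote the Riemann coordinates of its transform. We sample $\bar w$ on
a fine periodic mesh and run the front tracking algorithm of \cite[Chapter~7]{Bbook} for
the system \eqref{new}, making the same choices in each period.
The size of an $i$-front is $\sigma=w_i^+-w_i^-$. It is negative for shocks.
The other Riemann coordinate jumps by $\O(|\sigma|^3)$. Fronts meet two at a time, and
at most one $i$-front leaves an interaction into which an $i$-front enters.
The {\it source} of an interaction is
\[
\nu~\doteq~|\sigma_1^{out}-\sigma_1^{in}|+|\sigma_2^{out}-\sigma_2^{in}|,
\]
where $\sigma_i^{in},\sigma_i^{out}$ are the total sizes of the incoming and outgoing
$i$-fronts. If the accurate Riemann solver is applied to fronts of sizes $\sigma',\sigma''$, then
$\nu=\O(1)|\sigma'\sigma''|(|\sigma'|+|\sigma''|)$; see \cite[Lemma~2.1]{BMV}. If the simplified
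solver is applied, then $\nu=0$.

Divide $[0,K/V]$ into $\O(1/V)$ steps, so short that no front travels more than one period
in a step. At the beginning of each step, replace every non-physical front by the waves that solve
its Riemann problem, and count their strength as a source.
During one step only the variation over three periods matters, so the theory for small total
variation applies. As long as the total strength per period is at most $2V$, it gives
$\sum|\sigma'\sigma''|=\O(V^2)$ per period and per step. The interactions in one step thus have total
source $\O(V^3)$. Over all steps, the total strength per period stays below $V+\O(V^2)<2V$,
and the construction can be continued by induction. At each step the approximations converge in $\L^1$ to the
semigroup solution. Since this has zero mean, they take values of size $\O(V)$.

The number of steps does not depend on the accuracy. Hence, for every $\delta\in\,]0,V^2]$, we
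obtain an approximation on $[0,K/V]$ with the following properties, all sums being taken over one period.
\begin{itemize}
\item[{\bf (F1)}] $|w|=\O(V)$, and the total strength of the fronts is at most $V+\O(V^2)$.
\item[{\bf (F2)}] The sum of all sources is $\O(V^2)$.
\item[{\bf (F3)}] Rarefaction fronts have size at most $\delta$, and non-physical fronts have total
strength at most $\delta$. The speed of a shock is within $\delta$ of the
Rankine--Hugoniot speed. The speed of an $i$-rarefaction front is within $\delta$ of the
value of $\mu_i$ on either side.
\end{itemize}

We need a form of the decay of positive waves \cite{BC98,GL} whose error is small over a whole
breaking time. For $s\ge0$, let $\M_i(u,s)$ be the mass on $\T$ of the positive part of the
measure $s\,Du_i-dx$. Equivalently,
\[
\M_i(u,s)~=~\sup~\sum_l\Big(s\,\big(u_i(x'_l)-u_i(x_l)\big)-(x'_l-x_l)\Big),
\]
where the supremum is over finite families of disjoint arcs $]x_l,x_l']$. By periodicity,
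\begin{equation}\label{tvM}
\TV\{u_i\}~\le~\frac2s\,\big(1+\M_i(u,s)\big).
\end{equation}

\begin{lemma}\label{l:31}
If $\bar u\in\D(V)$ and $t,t_0\in[0,K/V]$, then $S_t\bar u\in\D(2V)$ and
\begin{equation}\label{ol}
\M_i(S_t\bar u,\,t+t_0)~\le~\M_i(\bar u,t_0)+\O(V).
\end{equation}
\end{lemma}

\pf {\bf 1.} The first claim follows from (F1). Passing from $u,x$ to $w,y$ changes
$\M_i(\cdot,s)$ by $\O(sV^2+V)$. It is therefore enough to prove \eqref{ol} for $w$.

In a front tracking approximation, call {\it block} a set of consecutive $i$-fronts on the
circle. Its size is the sum of their sizes, and its length is the length of the arc from the first
to the last. Fix $N$, and let $M(t)$ be the maximum, over all families of at most $N$
disjoint blocks, of
\[
\sum_{\rm blocks}\Big((t+t_0)\cdot\hbox{size}-\hbox{length}\Big).
\]
The empty family is allowed.

\step2 Between interaction times, $M$ is a maximum of finitely many affine functions.
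In a maximizing family each block begins and ends with a rarefaction front, since
dropping a shock at either end increases the sum. By (F3), the derivative of the length of such a
block is the sum of the jumps of $\mu_i$ over its arc, up to $\O(\delta)$.
By \eqref{nf}, the jump of $\mu_i$ is $\sigma(1+\O(V))$ across an $i$-front, and
$\O(V)|\sigma|$ across a front of the other family. Hence $\dot M\le\O(V^2+N\delta)$ a.e.

Now take a maximizing family just after an interaction. Remove the newly created $i$-fronts, and
replace any other outgoing $i$-front by the incoming ones. If two $i$-fronts have cancelled
completely inside a block, add them to that block. We obtain a family of blocks before the
interaction, whose lengths are no larger and whose total size differs by at most $\nu$.
Thus $M$ increases by at most $(t+t_0)\nu$. By (F2),
\[
M(t)~\le~M(0+)+\O(V)+\O(N\delta/V).
\]

\step3 At time $0+$ we can enlarge the blocks so that they contain whole rarefaction fans, and
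join those that share a fan. This does not decrease the sum. Up to a total error $\O(V^3)$, the
sizes are then increments of $\bar w_i$ over disjoint arcs, each of which is longer than its block by one
mesh interval. As the mesh is refined, $M(0+)\le\M_i(\bar w,t_0)+\O(t_0V^3)+o(1)$.

At time $t$, the $i$-fronts in $N$ given disjoint arcs form at most $N$ blocks. Their total size
differs from the sum of the increments of $w_i$ by $\O(V^3+\delta)$. Along a subsequence the
approximations converge at a.e.~$y$. Choosing such points as endpoints and letting
$\delta\to0$ with $N$ fixed, we obtain \eqref{ol}. \eop

In particular we recover the decay theorem of Glimm and Lax for these data.

\begin{cor}\label{c:decay}
There is $V_0>0$ such that, for $V\le V_0$ and $\bar u\in\D(V)$, the solution $S_t\bar u$ is
defined for all $t\ge0$, and $\TV\{S_t\bar u\}\le\min\{2V,\,40/t\}$.
Moreover $S_{10/V}\bar u\in\D(V/2)$.
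\end{cor}

\pf Take $K=10$ and $t_0=0$. By \eqref{tvM} and \eqref{ol}, the variation at time $10/V$ is at
most $4(1+\O(V))V/10\le V/2$. Iterate, with $V_j=2^{-j}V$ and $t_j=10(2^j-1)/V$.
On $[t_j,t_{j+1}]$ the variation is at most $2V_j$, and $t_{j+1}\le20/V_j$. \eop

\section{The difference of two periodic solutions}\label{sec:4}

As in \cite{BLY,LY}, we decompose the difference of two states $w,\wt w$ along Hugoniot curves.
There is a unique state $w^*$ on the first Hugoniot curve through $w$ such that $\wt w$
lies on the second Hugoniot curve through $w^*$. Set
\[
q_1\doteq w_1^*-w_1,\qquad\qquad q_2\doteq\wt w_2-w_2^*,
\]
and let $\Lambda_1,\Lambda_2$ be the Rankine--Hugoniot speeds of these two jumps. Then
\begin{equation}\label{dec}
\wt U-U=\sum_iq_i\,r_i\,,\qquad\qquad F(\wt U)-F(U)=\sum_iq_i\Lambda_i\,r_i\,,
\end{equation}
where $r_1=(U^*-U)/q_1$ and $r_2=(\wt U-U^*)/q_2$. All these are smooth functions of
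$(w,\wt w)$. We have $w^*=(\wt w_1,w_2)+\O(|q|^3)$, and the speed of a small jump equals the characteristic speed
at its midpoint, up to second order terms. By Lemma~\ref{l:21}, up to terms of second order in $(w,\wt w)$,
\begin{equation}\label{exp}
\Lambda_i\simeq\bar\lambda_i+\frac{w_i+\wt w_i}2\,,\qquad\qquad
r_i\simeq{\bf e}_i+\frac{w_i+\wt w_i}2\,U_{w_iw_i}(0).
\end{equation}
Here ${\bf e}_1,{\bf e}_2$ is the standard basis. The right-hand sides do not involve the other family.
This is what we gain from the change of variable.

\begin{lemma}\label{l:41}
Let one of the states $w,\wt w$ be fixed, while the other jumps along the $k$-th Hugoniot curve,
with size $\sigma$ and speed $s$. Assume that all states have size $\O(V)$. Let $\kappa=1$ if
$\wt w$ jumps and $\kappa=-1$ if $w$ jumps. Denote left and right values by $-$ and $+$, let
$j\ne k$, and set
\[
E\doteq|\sigma|\Big(|q_k^-q_k^+|+V|q_j^-|\Big),\qquad\qquad
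R_i\doteq q_i^+(\Lambda_i^+-s)-q_i^-(\Lambda_i^--s).
\]
Then
\begin{align}
&q_k^+-q_k^-~=~\kappa\sigma\,\big(1+\O(V)\big),\label{ja}\\
&\Lambda_k^\mp-s~=~-\tfrac12\,\kappa\,q_k^\pm+\O(V)\,|q^\pm|,\label{jb}\\
&|R_1|+|R_2|~=~\O(E),\qquad\qquad V|\sigma|\,|q_j^+|~=~\O(E).\label{jc}
\end{align}
\end{lemma}

\pf The formula \eqref{ja} holds because $q=\wt w-w+\O(|\wt w-w|^3)$.

Regard $\Lambda_k^--s$ as a smooth function of $w^+$, $\sigma$ and $q^+$. By \eqref{exp}, its
linear part at the origin is $-\kappa q_k^+/2$. It vanishes when $q^+=0$. Indeed, in that case $w^+=\wt w^+$,
so $w^-$ and $\wt w^-$ are the two sides of the given jump, and $\Lambda_k^-=s$.
This proves \eqref{jb} for $\Lambda_k^-$. The argument for $\Lambda_k^+$ is symmetric.

By \eqref{dec} and the Rankine--Hugoniot equations, $\sum_iq_i(\Lambda_i-s)r_i$ has the same
value on the two sides. Hence
\[
\sum_iR_i\,r_i^+~=~-\sum_iq_i^-(\Lambda_i^--s)(r_i^+-r_i^-).
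\]
By \eqref{exp}, $r_k^+-r_k^-=\O(|\sigma|)$ and $r_j^+-r_j^-=\O(V|\sigma|)$. Using \eqref{jb} we get
$|R_1|+|R_2|=\O(E+V^2|\sigma||q_j^+|)$. Since $\Lambda_j^+-s$ is bounded away from zero,
$|q_j^+|=\O(|q_j^-|+|R_j|)$. For $V$ small, these two bounds give \eqref{jc}. \eop

\begin{prop}\label{p:42}
Let $w,\wt w$ be the Riemann coordinates of the transforms of two solutions with data in $\D(V)$.
For $i=1,2$, $0\le t_1\le t_2\le K/V$, and every Lipschitz function $\vp\ge0$ on $[t_1,t_2]\times\T$,
\begin{equation}\label{key}
\bigg[\int\vp\,|q_i|\,dy\bigg]_{t_1}^{t_2}~\le~
\int_{t_1}^{t_2}\!\!\int(\vp_t+\Lambda_i\vp_y)\,|q_i|\,dy\,dt
+\O(V)\,\|\vp\|_{\L^\infty}\,\|q(0)\|.
\end{equation}
\end{prop}

\pf {\bf 1.} Replace both solutions by front tracking approximations. We may assume that a
front of one meets a front of the other only at isolated times. Denote the position, size
and family of a physical front by $y_\alpha,\sigma_\alpha,k_\alpha$. Let $\kappa_\alpha=1$ for
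fronts of $\wt w$ and $\kappa_\alpha=-1$ for fronts of $w$.

The weights in \cite{BLY} count the waves to the left or to the right of a point.
On the circle we use instead the sawtooth functions
\[
\psi_{1}(z)\doteq1-\{z\},\qquad\qquad\psi_{-1}(z)\doteq\{z\},
\]
where $\{z\}$ is the fractional part. They take values in $[0,1]$, and $\psi_{\pm1}$ jumps by
$\pm1$ at the integers. With ${\rm sign}\,0=1$, $\iota_1=1$ and $\iota_2=-1$, define
\[
W_i(t,y)~\doteq~V+\sum_{k_\alpha=i}|\sigma_\alpha|\,
\psi_{\kappa_\alpha\,{\rm sign}\,q_i(t,y)}(y-y_\alpha)
+V\sum_{k_\alpha\ne i}|\sigma_\alpha|\,\psi_{\iota_i}(y-y_\alpha),
\]
\[
G(t)~\doteq~\sum_i\int W_i\,|q_i|\,dy.
\]
Then $V\le W_i\le\O(V)$. Fronts of the family $i$ have speed $\Lambda_i+\O(V)$, while the last sum
carries a factor $V$. Therefore, away from the fronts,
\begin{equation}\label{drift}
\partial_tW_i+\Lambda_i\,\partial_yW_i~=~\O(V^2).
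\end{equation}

\step2 Consider a physical front of the family $k$. For the moment, treat it as an exact jump as
in Lemma~\ref{l:41}, and set $\Phi_i\doteq|q_i|(\Lambda_i-s)$. We claim that, for some $c>0$,
\begin{equation}\label{front}
\Phi_i^+-\Phi_i^-~\le~\O(E+\delta|\sigma|),\qquad\qquad
\sum_i\big(W_i^+\Phi_i^+-W_i^-\Phi_i^-\big)~\le~-cE+\O(\delta|\sigma|).
\end{equation}
We write $\Delta_i\doteq W_i^+\Phi_i^+-W_i^-\Phi_i^-$.

\medskip\noindent CASE 1: $i=j\ne k$. If $q_j^-,q_j^+$ have the same sign, then
$\Phi_j^+-\Phi_j^-=\pm R_j$ and $W_j^+-W_j^-=\iota_jV|\sigma|$. Moreover $\iota_j(\Lambda_j^--s)$
is negative and bounded away from zero. Hence
\begin{equation}\label{c1}
\Delta_j~=~W_j^+(\Phi_j^+-\Phi_j^-)+(W_j^+-W_j^-)\Phi_j^-~\le~-cV|\sigma||q_j^-|+\O(VE).
\end{equation}
If the signs differ, then $|\Phi_j^+|+|\Phi_j^-|=|R_j|=\O(E)$. In particular $q_j^-=\O(E)$,
and the bound \eqref{c1} still holds.

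\medskip\noindent CASE 2: $i=k$, and $q_k^-,q_k^+$ have the same sign. Then
$\Phi_k^+-\Phi_k^-=\pm R_k$ and $W_k^+-W_k^-=\kappa|\sigma|\,{\rm sign}\,q_k^-$.
By \eqref{jb} and \eqref{jc},
\begin{equation}\label{c2}
\Delta_k~\le~-c\,|\sigma|\,|q_k^-q_k^+|+\O(VE).
\end{equation}

\noindent CASE 3: $i=k$, and the signs differ. By \eqref{ja}, $|q_k^-|+|q_k^+|\le2|\sigma|$.
If the front is a shock, then $\kappa q_k^-\ge0\ge\kappa q_k^+$, and \eqref{jb}, \eqref{jc} give
\[
\Phi_k^+~\le~-\tfrac14|q_k^-q_k^+|+\O(E),\qquad\qquad
-\Phi_k^-~\le~-\tfrac14|q_k^-q_k^+|+\O(E).
\]
Since $W_k^\pm\ge V$ and $\sigma=\O(V)$, this implies \eqref{c2}. If the front is a rarefaction,
then $|\sigma|\le\delta$. In this case $\Phi_k^\pm=\O(\delta|\sigma|+E)$ and $q_k^-q_k^+=\O(\delta|\sigma|)$, so
\eqref{c2} holds with an additional error $\O(\delta|\sigma|)$.

\medskip
The first bound in \eqref{front} has been obtained in each case. The second follows by adding
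\eqref{c1} and \eqref{c2}, because $V$ is small.

The actual fronts have speed errors $\O(\delta)$, and the right state of a rarefaction
front is at distance $\O(|\sigma|^3)$ from the Hugoniot curve. Both $|q_i|$ and $W_i|q_i|$ are
Lipschitz functions of the states, and their jumps are $\O(|\sigma|)$. These defects therefore
add only $\O(\delta|\sigma|)$ to \eqref{front}. A non-physical front contributes at most a constant
times its strength.

\step3 Let $E_\alpha$ be the value of $E$ at the front $\alpha$, and set
\[
Q\doteq\int_0^{K/V}\sum_\alpha E_\alpha\,dt,\qquad\qquad N\doteq\sup_{t\le K/V}\|q(t)\|.
\]
By the first bound in \eqref{front}, in the sense of distributions
\begin{equation}\label{dist}
\partial_t|q_i|+\partial_y\big(\Lambda_i|q_i|\big)~\le~{\bf m},
\end{equation}
where ${\bf m}\ge0$ is a measure of mass $\O(Q+\delta/V)$ on $[0,K/V]\times\T$.
In particular $N\le\|q(0)\|+\O(Q+\delta/V)$.

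Between interaction times, \eqref{drift} and the second bound in \eqref{front} give
\[
\dot G~\le~-c\sum_\alpha E_\alpha+\O(V^2)N+\O(\delta).
\]
At an interaction all the fronts involved have the same position, and the kernels are
nonnegative. Each weight thus increases by at most $\nu$, and $G$ by at most $\nu N$.
We integrate in time, using (F2), $G\ge0$ and $G(0+)=\O(V)N$. The result is
$Q=\O(VN+\delta/V)$. Together with the bound on $N$, for $V$ small this yields
\[
Q~=~\O(V)\,\|q(0)\|+\O(\delta/V).
\]
Testing \eqref{dist} with $\vp$ and letting $\delta\to0$, we obtain \eqref{key}. \eop

\section{Proof of Theorem~\ref{t:1}}\label{sec:5}

{\bf 1.} Let $u(t)=S_t\bar u$ and $\wt u(t)=S_t\bar v$, with potentials $P,\wt P$. Set $d=\wt u-u$ and
$D=\sup_{t\le K/V}\|d(t)\|$. Since both solutions have zero mean, the linear part of the
flux has zero integral. Hence
\[
\frac d{dt}\int P\,dx=-\int f(u)\,dx=\O(V^2),\qquad\qquad
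\frac d{dt}\int(\wt P-P)\,dx=\O(V)\,D.
\]
On $[0,K/V]$ the potentials thus have size $\O(V)$, and $\|\wt P-P\|_{\L^\infty}=\O(D)$.
By \eqref{dec}, $q=\wt U-U+\O(V)|\wt U-U|$. For every Lipschitz function $\vp$ on $\T$ and every
$t\in[0,K/V]$, Lemma~\ref{l:22} now gives
\begin{equation}\label{cmp}
\int\vp\,|q_i(t)|\,dy-\int\vp\,|d_i(t)|\,dx~=~\O(V)\,\|\vp\|_{W^{1,\infty}}\,D.
\end{equation}
Take $\vp\equiv1$ in \eqref{key} and \eqref{cmp}. We find $\|d(t)\|\le\|d(0)\|+\O(V)D$, and hence
\begin{equation}\label{one}
D~\le~\big(1+\O(V)\big)\,\|d(0)\|.
\end{equation}

\step2 Choose $K=10$, and apply \eqref{one} on each of the intervals $[t_j,t_{j+1}]$ in the proof of
Corollary~\ref{c:decay}. After reducing $V_0$ if needed, the Lipschitz constant at any time is at most
\[
\prod_{j\ge0}\big(1+\O(2^{-j}V)\big)~\le~1+CV.
\]
This proves \eqref{lip}. \eop

\section{Cancellation inside a shock}\label{sec:6}

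We first record that, on the time scale $1/\ve$, each component follows the Burgers equation.
This is the limit of weakly nonlinear geometric optics, studied in \cite{DM,Sch}.
We include a short proof.

\begin{lemma}\label{l:61}
Fix $B'>0$. As $\ve\to0$, uniformly for $\bar u\in\D(B'\ve)$ and $\tau\in[0,1]$,
\[
\Big\|\ve^{-1}\big(S_{\tau/\ve}\bar u\big)_i\big(\cdot+\bar\lambda_i\tau/\ve\big)
-\B_\tau(\bar u_i/\ve)\Big\|~\to~0.
\]
\end{lemma}

\pf Take any sequence $\ve\to0$ and any data in $\D(B'\ve)$. Let $z_i(\tau,X)$ be the first
function inside the norm. By \eqref{norm}, for $j\ne i$ and suitable constants $c_i,c_i'$,
\[
\partial_\tau z_i+\partial_X\Big(\tfrac12z_i^2+c_iz_iz_j^\sharp+c_i'(z_j^\sharp)^2+\O(\ve)\Big)=0,
\qquad z_j^\sharp(\tau,X)\doteq z_j\Big(\tau,X+\frac{\bar\lambda_i-\bar\lambda_j}\ve\,\tau\Big).
\]
The functions $z_i$ and these fluxes have uniformly bounded variation in $X$. Along a
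subsequence, $z_1$ and $z_2$ therefore converge in ${\cal C}([0,1];\L^1)$. Approximate their limits by
trigonometric polynomials and use the Riemann--Lebesgue lemma. Since $z_j$ has zero mean,
$z_iz_j^\sharp$ converges weakly to zero, while $(z_j^\sharp)^2$ converges weakly to a function of
$\tau$ alone. The limit of $z_i$ thus solves the Burgers equation. By \eqref{ol} with $t_0=0$, it
satisfies Oleinik's inequality $\partial_Xz_i\le1/\tau$, and hence it is the entropy solution.
We conclude by the $\L^1$ contraction property of $\B_\tau$. \eop

Let $\phi_\theta$ be as in (H). Set $\theta_i=\theta$ if $\beta_i>0$, and $\theta_i=\theta+1/2$ if
$\beta_i<0$. The $i$-th component of $\phi_\theta$ is then $|\beta_i|\sin2\pi(x-\theta_i)$.
The next result says that only the part of the difference located near $\theta_i$ can survive.

\begin{prop}\label{p:62}
For every $r\in\,]0,1/4[$ there exist an integer $n\ge2$ and $\zeta,\ve_1>0$ with the following
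property. Let $\ve\le\ve_1$ and $\theta\in\T$. Let $u^k,v^k$ solve \eqref{chain} with the same kicks, and assume
\[
u^0-\ve\phi_\theta\in\D(\zeta\ve),\qquad v^0-\ve\phi_\theta\in\D(\zeta\ve),\qquad
\eta_k\in\D(\zeta)\quad\hbox{for }1\le k<n.
\]
Then
\begin{equation}\label{con}
\|u^n-v^n\|~\le~2\sum_{i=1,2}\int_{|x-\theta_i|<r}|u_i^0-v_i^0|\,dx+\frac1{12}\,\|u^0-v^0\|.
\end{equation}
\end{prop}

\pf We choose $n$ in Step 1. We then consider an arbitrary sequence of data and kicks as above, with
$\ve,\zeta\to0$, and show that \eqref{con} eventually holds. This is enough to prove the proposition.
The symbol $o(1)$ refers to this sequence.

Let $u,\wt u$ be the two solutions of \eqref{kick}, $d=\wt u-u$, and $D_0=\|d(0)\|$. By
Corollary~\ref{c:decay} their variations are $\O(\ve)$, so the previous sections apply with
$V$ a fixed multiple of $\ve$ and a fixed $K$. The kicks do not change $d$. By Theorem~\ref{t:1},
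$\|d(t)\|\le(1+o(1))D_0$ for $t\le n/\ve$. Fix $i\in\{1,2\}$.

\step1 {\it The Burgers solution.} Let $b(\tau,\cdot)=\B_\tau(|\beta_i|\sin2\pi X)$. This function is odd in
$X$. For $0\le X\le1/2$ it equals $|\beta_i|\sin2\pi X_0$, where $X_0$ is the smallest nonnegative root of
\begin{equation}\label{char}
X_0+\tau\,|\beta_i|\sin2\pi X_0~=~X.
\end{equation}
At $X=1/2$ we mean the limit from the left, which we call $c(\tau)$. With this convention $b$ is continuous on
$[0,\infty[\,\times[0,1/2]$, and it is positive for $0<X<1/2$. Its only shock stands at $X=1/2$ and has
strength $2c(\tau)$. Choose $n$ so large that
\[
\ell~\doteq~\frac{1/2-r}{n-1}~<~\min\big\{|\beta_1|,|\beta_2|\big\}\,\sin2\pi r.
\]
If $\tau>0$ and $X\le r+\ell\tau$, the root of \eqref{char} satisfies $X_0<r$, and $b=(X-X_0)/\tau$. It follows that
\[
b(\tau,r+\ell\tau)>\ell\quad\hbox{for }0\le\tau\le n-1,\qquad\qquad
c(\tau)\ge c_0\doteq\frac1{4n}\quad\hbox{for }n-1\le\tau\le n.
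\]
Set $\tau_0=1/(2\pi|\beta|)$. By continuity we can fix $h\in\,]0,r[$ such that, for both values of $i$,
\begin{equation}\label{hh}
b(\tau,X)>\ell\quad\hbox{if}~~0\le r+\ell\tau-X\le h,~~\tau\le n-1,\qquad\quad
\frac{3h}{\tau_0}\le\frac{c_0}4\,,\qquad\frac{128\,h}{c_0}\le\frac1{24}\,.
\end{equation}

\step2 {\it Convergence.} On each interval $[k/\ve,(k+1)/\ve[$ we transform both solutions by
\eqref{y}, with potentials that have zero mean at time $k/\ve$. In the variables $\tau=\ve t$ and
$X=y-\theta_i-\bar\lambda_it$, set
\[
z\doteq U_i/\ve,\qquad\wt z\doteq\wt U_i/\ve,\qquad
\widehat\Lambda\doteq(\Lambda_i-\bar\lambda_i)/\ve=\tfrac12(z+\wt z)+\O(\ve).
\]
The inequality \eqref{key} keeps its form, with $\vp_\tau+\widehat\Lambda\vp_X$ as the integrand.
Both $z$ and $\wt z$ have the following properties.
\begin{itemize}
\item[(a)] $\|z(\tau)-b(\tau)\|=o(1)$, uniformly for $\tau\in[0,n[$.
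\item[(b)] The positive variation of $z(\tau,\cdot)$ on any arc $I$ is at most $|I|/\tau_0+o(1)$,
uniformly in $\tau$ and $I$.
\item[(c)] $\|z(\tau)-z(\tau')\|=\O(1)|\tau-\tau'|$ for $\tau,\tau'\in[n-1,n[$.
\end{itemize}
For (a), apply Lemma~\ref{l:61} $n$ times, and recall that $y=x+\O(\ve)$ and $U=u+\O(\ve^2)$.
For (b), take $t_0=\tau_0/\ve$. Initially $\M_i(u^0,t_0)\le\tau_0\zeta$. The quantity
$\M_i(u(t),t+t_0)$ increases by $\O(\ve)$ between two kicks, by \eqref{ol}, and by at most
$(n+\tau_0)\zeta$ at a kick. It therefore remains $o(1)$. This gives (b), because $dy/dx=1+\O(\ve)$ and $U-u$ has variation
$\O(\ve^2)$. Finally, (c) holds because $F_i(U)-\bar\lambda_iU_i$ has variation $\O(\ve^2)$.

By (b), up to $h'/\tau_0+o(1)$, the value $z(\tau,X)$ is at most the mean of $z$ over $[X-h',X]$ and at least
its mean over $[X,X+h']$. Together with (a), this shows that $z$ and $\wt z$ converge to $b$
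uniformly on $\{|X|\le1/2-h'\}$, for every $h'>0$.

\step3 {\it The difference moves toward the shock.} For $|X|\le1/2$ define
\[
\xi(\tau)\doteq\min\Big\{r+\ell\tau,~\frac{1-h}2\Big\},\qquad\qquad
\vp(\tau,X)\doteq\min\Big\{1,~\frac2h\,\big(\xi(\tau)-|X|\big)_+\Big\}.
\]
The gradient of $\vp$ is supported in the set $\xi-h/2\le|X|\le\xi$. On this set
$\vp_\tau+\widehat\Lambda\vp_X=(2/h)(\dot\xi-\widehat\Lambda\,{\rm sign}\,X)$.
This is eventually negative, by uniform convergence, \eqref{hh}, and the positivity of $b$.
We apply \eqref{key} between kicks. At $\tau=0$ and on both sides of each kick we apply
\eqref{cmp}. All the errors are $\O(\ve/h)D_0$. Since $\vp=1$ for $|X|\le1/2-h$ and $\tau\ge n-1$, we obtain
\begin{equation}\label{out}
\int_{|X|\le1/2-h}|q_i(\tau,X)|\,dX~\le~\int_{|x-\theta_i|<r}|d_i(0,x)|\,dx+o(1)D_0\,,
\qquad n-1\le\tau<n.
\end{equation}

\step4 {\it There is a single shock at most times.} The limit in Step 2 does not yet exclude that the
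shock of $b$ is split into several nearby waves. We rule this out by computing the dissipation
for $\tau\in[n-1,n[$.

We use the chain rule for BV functions and the structure of semigroup solutions
\cite[Theorem~10.4]{Bbook}. Outside a countable set of times, all jumps are admissible shocks, lying on
countably many Lipschitz curves. The diffuse parts of the derivatives of $w_i$ satisfy
$\partial_tw_i+\mu_i\partial_yw_i=0$. Consider the measure
\[
\partial_t\big(w_i^2/2\big)+\partial_y\big(\bar\lambda_iw_i^2/2+w_i^3/3\big).
\]
By \eqref{nf}, its diffuse part is $\O(\ve^3)|\partial_yw_i|$. An $i$-shock of size $\sigma$ has speed
$\bar\lambda_i+(w_i^-+w_i^+)/2+\O(\ve^2)$, and contributes $\sigma^3/12+\O(\ve^3)|\sigma|$ per unit
time. A shock of the other family contributes $\O(\ve)|\sigma|^3$. We integrate, use (a), and compare
with the energy balance for $b$:
\begin{equation}\label{diss}
\int_{n-1}^n\,\sum_{i\hbox{\scriptsize-shocks}}\Big|\frac\sigma\ve\Big|^3d\tau
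~=~6\int\big(z^2(n-1)-z^2(n-)\big)\,dX+\O(\ve)~\longrightarrow~\int_{n-1}^n\big(2c(\tau)\big)^3\,d\tau.
\end{equation}
Let $A(\tau)$ be the largest of the numbers $|\sigma|/\ve$ in this sum. Fix $h'>0$. For the shocks with
$|X-1/2|>h'$ these numbers are uniformly $o(1)$, and have a bounded sum. For the remaining shocks, by (b),
their sum is at most $2b(\tau,1/2-h')+2h'/\tau_0+o(1)$. Letting $h'\to0$ slowly, we get
\[
A\le2c+o(1),\qquad\qquad\sum|\sigma/\ve|^3\le2c\,A^2+o(1).
\]
In view of \eqref{diss}, this forces $A\to2c$ in measure.

There is thus a set $\Sigma\subset[n-1,n[$ of measure $1-o(1)$ such that, for $\tau\in\Sigma$, the
function $z$ has an $i$-shock of strength $2c+o(1)$ at a point $Y(\tau)=1/2+o(1)$.
By (b) and uniform convergence, $z(Y-)\le c+o(1)$ and $z(Y+)\ge-c-o(1)$. Hence
$z(Y\mp)=\pm c+o(1)$. Using (b) again, and \eqref{hh}, we find for $\tau\in\Sigma$
\begin{equation}\label{sides}
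z\ge c_0/2~~\hbox{on }[\,\tfrac12-3h,\,Y[\,,\qquad\qquad
z\le-c_0/2~~\hbox{on }]Y,\,\tfrac12+3h].
\end{equation}
By \eqref{sides} and (c), the function $Y$ is uniformly Lipschitz on $\Sigma$. Extend it to $[n-1,n]$ with the same
Lipschitz constant, keeping $Y=1/2+o(1)$. At a.e.~$\tau\in\Sigma$, the derivative $\dot Y$ equals that of the shock
curve through $(\tau,Y(\tau))$. Therefore
\begin{equation}\label{slow}
\dot Y~=~\tfrac12\big(z(Y-)+z(Y+)\big)+\O(\ve)~=~o(1)\qquad\hbox{a.e.~on }\Sigma.
\end{equation}
After reducing $\Sigma$, the same statements hold for $\wt z$, with a curve $\wt Y$.

\step5 {\it The difference enters the shocks.} Let $J(\tau)$ be the closed interval with endpoints
$Y(\tau)$ and $\wt Y(\tau)$. Define
\[
\vp(\tau,X)\doteq\min\big\{{\rm dist}(X,J(\tau)),\,2h\big\},\qquad\qquad
H(\tau)\doteq\big\{X\,;~0<{\rm dist}(X,J(\tau))<2h\big\}.
\]
The function $\vp_\tau+\widehat\Lambda\vp_X$ is uniformly bounded, and vanishes a.e.~outside $H(\tau)$.
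For a.e.~$\tau\in\Sigma$ it is at most $-c_0/4$ on $H(\tau)$, by \eqref{sides} and \eqref{slow}.
Since $\|q\|\le2D_0$ by \eqref{cmp}, the inequality \eqref{key} yields
\[
\frac{c_0}4\int_\Sigma\int_{H(\tau)}|q_i|\,dX\,d\tau~\le~4hD_0+o(1)D_0\,.
\]
Eventually $\Sigma$ has measure at least $1/2$. Hence there is $\tau^*\in\Sigma$ such that
\begin{equation}\label{near}
\int_{H(\tau^*)}|q_i(\tau^*,X)|\,dX~\le~\Big(\frac{32\,h}{c_0}+o(1)\Big)D_0\,.
\end{equation}

\step6 {\it Cancellation.} At time $\tau^*$, the sets $\{|X|\le1/2-h\}$, $H$ and $J$ cover the circle.
Inside $J$ the function $q_i=\ve(\wt z-z)+\O(\ve^2)$ has constant sign, by \eqref{sides}.
Moreover $\int q_i\,dX=\O(\ve)D_0$, by \eqref{dec}, because $U$ and $\wt U$ have zero mean.
Therefore
\[
\|q_i(\tau^*)\|~\le~\bigg|\int q_i\,dX\bigg|+2\int_{\T\setminus J}|q_i|\,dX
~\le~2\int_{|x-\theta_i|<r}|d_i(0,x)|\,dx+\Big(\frac{64\,h}{c_0}+o(1)\Big)D_0\,,
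\]
where we used \eqref{out} and \eqref{near}. By \eqref{key} and \eqref{cmp} with $\vp\equiv1$, the same bound holds for
$\|u_i^n-v_i^n\|$. Summing over $i$ and recalling \eqref{hh}, we obtain \eqref{con}. \eop

\section{Proof of Theorem~\ref{t:2}}\label{sec:7}

{\bf 1.} Set $V=(40+B)\ve$, and take $\ve$ so small that $V\le V_0$. By
Corollary~\ref{c:decay}, one step of \eqref{chain} maps $\D(V_0)$ into $\D(V)$. By Theorem~\ref{t:1},
whatever the kicks, the first step multiplies the distance between two solutions by at most $1+CV_0$.
Each later step multiplies it by at most $1+CV$.

Choose $r\in\,]0,1/4[$ such that the three arcs $\{|x-\theta^l|<r\}$ are disjoint, and let $n,\zeta$ be given by
Proposition~\ref{p:62}. Fix an integer $m\ge16/\zeta$, and set $\zeta'=\min\{\zeta,1/(2m^2)\}$ and $N=m+n$.
By (H),
\[
p~\doteq~{\rm Prob}\big(\TV\{\eta_1\}<\zeta'\big)^{N-2}\cdot
\min_l\,{\rm Prob}\big(\TV\{\eta_1-\phi_{\theta^l}\}<\zeta/2\big)~>~0.
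\]
None of these constants depends on $\ve$.

\step2 Let $u^0,v^0\in\D(V)$. Assume first that $\eta_1,\dots,\eta_{m-1}$ have variation less than $\zeta'$.
Apply \eqref{ol} with $t=1/\ve$ and $t_0=0,1/\ve,\dots,(m-1)/\ve$ in turn. Each kick adds at most $m\zeta'$
to $\M_i$. For $\ve$ small we get
\[
\M_i\big(S_{1/\ve}u^{m-1},\,m/\ve\big)~\le~m^2\zeta'+\O(\ve)~\le~1.
\]
By \eqref{tvM}, the variation of $S_{1/\ve}u^{m-1}$ is at most $8\ve/m\le\zeta\ve/2$. The same is true for $v$.

The difference $u^m-v^m$ depends only on $\eta_1,\dots,\eta_{m-1}$. For each $i$, the three arcs
$\{|x-\theta_i^l|<r\}$ are disjoint. We can therefore choose an index $l$, as a measurable function of
$\eta_1,\dots,\eta_{m-1}$, such that
\[
\sum_{i=1,2}\int_{|x-\theta_i^l|<r}|u_i^m-v_i^m|\,dx~\le~\frac13\,\|u^m-v^m\|.
\]
Assume now also that $\TV\{\eta_m-\phi_{\theta^l}\}<\zeta/2$, and that $\eta_{m+1},\dots,\eta_{N-1}$ have
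variation less than $\zeta'$. Then Proposition~\ref{p:62} applies from step $m$ on, and gives
\[
\|u^N-v^N\|~\le~\Big(\frac23+\frac1{12}\Big)\|u^m-v^m\|~=~\frac34\,\|u^m-v^m\|.
\]
By independence, the event on which all these assumptions hold has probability at least $p$.
Outside this event we use the bound of Step 1. For $\ve$ small enough,
\[
\E\|u^N-v^N\|~\le~(1+CV)^N\Big(1-\frac p4\Big)\|u^0-v^0\|~\le~\Big(1-\frac p8\Big)\|u^0-v^0\|.
\]
Iterating by the Markov property, we obtain \eqref{sync} with $e^{-\gamma N}=1-p/8$.

\step3 The rest is the usual backward iteration for random maps \cite{DF}. Let $u^{k,j}$, $k\ge-j$, be the
solution of \eqref{chain} that vanishes at step $-j$. By \eqref{sync},
\[
\E\|u^{k,j+1}-u^{k,j}\|~\le~Ce^{-\gamma(k+j)}\,\ve B.
\]
Hence $u^{k,j}$ converges almost surely in $\L^1$ as $j\to\infty$. The limit $u_*^k\in\D(V)$ is a fixed
function of $(\eta_k,\eta_{k-1},\dots)$, so it is stationary. It solves \eqref{chain} because
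$S_{1/\ve}$ is continuous.

Let $(v^k)_{k\in\Z}$ be another solution as in (ii). Applying \eqref{sync} from step $k-j$, conditionally on
the earlier kicks, we get $\E\|v^k-u_*^k\|=\O(e^{-\gamma j})$ for every $j$. Thus $v^k=u_*^k$ almost surely.
In the same way, if $u^0\in\D(V_0)$ is independent of the kicks, then
\begin{equation}\label{last}
\E\|u^k-u_*^k\|~\le~Ce^{-\gamma k}\,\E\|u^0-u_*^0\|.
\end{equation}
The series $\sum_ke^{\gamma k/2}\|u^k-u_*^k\|$ therefore has finite expectation, which completes the proof of (ii).
The bound in (iii) is a consequence of \eqref{last}. Applied to any stationary initial law, it shows that this
law is $\pi_\ve$. \eop

\noindent{\bf Proof of Corollary~\ref{c:3}.} Take $u^0=0$. Define $\hat b^0=0$ and
\[
\hat b^k~=~\big(\B_1\hat b^{k-1}\big)\big(\cdot-\bar\lambda_i/\ve\big)+\eta_{k,i}\,.
\]
By Lemma~\ref{l:61} and the contraction property of $\B_1$, for fixed $k$ we have
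$\|u_i^k/\ve-\hat b^k\|\to0$ as $\ve\to0$, uniformly over the kicks. Since $\B_1$ commutes with translations and
the law of the kicks is translation invariant, $\hat b^k$ has the same law as $b^k$.
By \eqref{last} and $\|u_*^0\|\le(40+B)\ve$,
\[
\limsup_{\ve\to0}~\W\Big({\rm law}(b^k),\ {\rm law}(u_{*,i}^0/\ve)\Big)~\le~C(40+B)\,e^{-\gamma k}.
\]
The laws of $b^k$ thus form a Cauchy sequence. Their limit is stationary for the kicked Burgers
equation, and it is also the limit of the law of $u_{*,i}^0/\ve$. \eop

\end{document}
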